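\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ralg}{\R_{\mathrm{alg}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
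\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ini}{in}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Arithmetic orbits and algebraic flats]{An asymptotic formula for arbitrary orbits of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic group and $v$ a rational vector in a representation of the ambient algebraic group. We prove an asymptotic formula for the smoothed number of points of $\Gamma v$ in expanding regions, with no assumption on the group, the representation or the stabilizer. The main term is $T^a(\log T)^b$ times an average along finitely many flats, defined over the algebraic numbers, in auxiliary arithmetic quotients. The flats are points for split spherical varieties and lie in compact tori for all spherical varieties. In general they cannot be removed, since they can encode the continued fraction of an algebraic number. The proof relies on (1) an equidistribution criterion for algebraic families of translates of a homogeneous measure, obtained from a non-divergence criterion and Ratner's theorem; (2) Schmidt's subspace theorem, which identifies the limiting subgroup and the flat along which its orbit moves.
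\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\bG$ be a connected linear algebraic group over $\Q$, let $\Gamma\subset\bG(\Q)$ be an arithmetic subgroup, and let $v\neq0$ be a rational vector in a $\Q$-representation $V$. For a norm on $V_\R$ put
\[
\cN(T):=\#\{w\in\Gamma v\mid \norm{w}\le T\}.
\]
Following Duke--Rudnick--Sarnak \cite{DRS}, one asks
\[
\text{How does }\cN(T)\text{ behave as }T\to\infty\,?
\]
This includes counting the integer points on a closed orbit of a reductive group. The orbit $\Gamma v$ is a finite union of translates of the orbit of any normal subgroup of finite index. So we may and do assume that $\bG$ has no non-trivial $\Q$-characters and that $\Gamma\subset G:=\bG(\R)^\circ$.

Formulas of the shape $cT^a(\log T)^b$ are known in the following situations, among others:
\begin{itemize}
\item[1.] symmetric stabilizers without $\Q$-characters \cite{DRS,EM,GOS}, and group varieties \cite{Mau,GW};
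\item[2.] reductive stabilizers without $\Q$-characters that lie in no proper $\Q$-parabolic subgroup, under a non-focusing condition \cite{EMS}, or that are large in $\bG$ \cite{Z3};
\item[3.] certain orbits whose stabilizer is a maximal torus with $\Q$-characters \cite{OS,SZ,Z0}, and toric varieties \cite{San}.
\end{itemize}
The dynamical approach compares $\cN(T)$ with an average of translates of a homogeneous measure on $G/\Gamma$. For a general orbit these translates may escape to infinity, or focus on orbits of intermediate subgroups. Escape is governed by the non-divergence criterion of Zhang \cite{Z1}, which was proved with such applications in mind.

In this paper we treat every orbit. A third phenomenon appears: the intermediate orbit need not settle down, and may keep moving along a diagonal flow. We show that nothing else happens. Write $L:=\bL(\R)^\circ$ and $\Gamma_L:=\Gamma\cap L$ for a subgroup $\bL$, and let $\Ralg$ be the field of real algebraic numbers. An \textbf{algebraic flat} consists of
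\begin{itemize}
\item $\Q$-subgroups $\bM\trianglelefteq\bN$ of $\bG$, with $\bM$ connected and without non-trivial $\Q$-characters, and the arithmetic quotient $Y:=N/M\Gamma_N$;
\item a continuous homomorphism $\lambda$ from a real vector space into a torus of $\bN$ that is defined and split over $\Ralg$;
\item a simplex $\Delta$ in that vector space.
\end{itemize}
Let $\sigma_T$ be the image on $Y$ of the uniform probability measure on $\Delta$ under $\theta\mapsto\lambda((\log T)\theta)$.

\begin{thm}\label{thmMain}
There exist $a\in\Q_{\ge0}$, $b\in\Z_{\ge0}$ and finitely many algebraic flats $(Y_j,\lambda_j,\Delta_j)$ with $\dim\Delta_j=b$ such that:
\begin{enumerate}
\item for every $f\in C_c(V_\R)$ there are $\Psi_j\in C_0(Y_j)$ with
\[
\sum_{w\in\Gamma v}f(w/T)=T^a(\log T)^b\Big(\sum_j\sigma_{j,T}(\Psi_j)+o(1)\Big);
\]
\item for every $j$ and every compact $K\subset Y_j$ there is $C>0$ with
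\[
\cN(CT)\ge T^a(\log T)^b\big(C^{-1}\sigma_{j,T}(K)-o(1)\big).
\]
\end{enumerate}
\end{thm}

The numbers $a$ and $b$ are the value of an explicit piecewise linear maximization problem and the dimension of its set of solutions (Section \ref{secOutline}). The error term is ineffective, and it may exceed the main term at times when the flats are far out in a cusp. Even then $a$ is the true exponent (Remark \ref{rmkExp}).

\begin{coro}\label{coroPure}
If every $\sigma_{j,T}$ converges weak-$*$ and some limit is non-zero, then $\cN(T)\sim cT^a(\log T)^b$ with $c>0$, for every norm. This is so, with all $\lambda_j$ trivial, in each of the following cases:
\begin{enumerate}
\item in the compactification of Section \ref{secCharts}, every boundary stratum with a real point is geometrically irreducible;
\item $\bG$ is split semisimple and $\bG v$ is spherical.
\end{enumerate}
\end{coro}

Case (1) puts no condition on the size of the stabilizer, which may be trivial.

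\begin{coro}\label{coroAP}
Let $\bG$ be reductive. Assume that $\bG v$ is spherical, or that the identity component of the stabilizer contains a regular semisimple element of $\bG$. Then $\cN(T)\asymp T^a(\log T)^b$, and for every $f\in C_c(V_\R)$ there is a Bohr almost periodic function $P_f$ with
\[
\sum_{w\in\Gamma v}f(w/T)=T^a(\log T)^b\big(P_f(\log T)+o(1)\big).
\]
\end{coro}

The flats cannot be dropped from Theorem \ref{thmMain}.

\begin{thm}\label{thmExample}
Let $\alpha$ be a totally real algebraic irrational number. There are a semisimple $\bG$, a closed orbit with finite stabilizer and a norm such that:
\begin{enumerate}
\item $\cN(T)\ll T^4$, and $\cN(T)$ is not asymptotic to any $cT^a(\log T)^b$;
\item $\cN(T)\gg T^4$ if and only if $\alpha$ has bounded partial quotients.
\end{enumerate}
\end{thm}

So making the main term explicit in all cases would settle a classical open problem on continued fractions. We do not attempt this.

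Several ingredients come from earlier work. Proposition \ref{propNondiv} extends \cite[Proposition 4.2]{Z1} and rests on the same covolume inequality. Theorem \ref{thmCriterion} follows the line of \cite{Sh94,EMS}. In its proof we replace the usual linearization by appending a derivative to the lattice, an idea taken from \cite{BKM}. The combination of non-divergence with the subspace theorem is due to Breuillard--de Saxc\'e \cite{BdS}, who determine successive minima up to subexponential factors. Our group $\bM$ is an arithmetic analogue of the hull of Bersudsky--Shah--Xing \cite{BSX}, whose curves are assumed to contract no real vector. Here contraction is allowed, and it produces $\lambda$. Obstructions to equidistribution coming from number fields appear in \cite{SY}. The boundary analysis is modelled on \cite{CLT,Z2,Z3}, and our notion of admissibility is related to the analytic obstruction of Wilsch \cite{Wil}.

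\subsubsection*{Organization of the paper}
Section \ref{secPrelim} contains notation and quoted results. Section \ref{secOutline} states the three results from which Theorem \ref{thmMain} follows. They are proved in Sections \ref{secEqui} and \ref{secRay}. The counting is done in Section \ref{secCount}. The corollaries and Theorem \ref{thmExample} are proved in Section \ref{secCases}.

\section{Preliminaries}\label{secPrelim}

\subsection{Notations}
Representations and characters are over $\Q$ unless stated otherwise. We fix the following:
\begin{itemize}
\item an embedding $\bG\subset\SL_n$, which defines $\norm{g}$; Lie algebras are denoted by gothic letters;
\item on each representation $V$ of $\bG$, a Euclidean norm and a $\Gamma$-stable lattice $V(\Z)$;
\item for a rational subspace $W$, the wedge product $\Lambda_W$ of a basis of $W(\Z):=W\cap V(\Z)$;
\item for a connected $\Q$-subgroup $\bL$ without characters, the $L$-invariant probability measure $\mu_L$ on $L\Gamma/\Gamma$;
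\item the identity component $\bS$ of the stabilizer of $v$, and the identity component $\bH$ of the common kernel of the characters of $\bS$;
\item the split torus $\bA:=\bS/\bH$ and the variety $\bU:=\bG/\bH$.
\end{itemize}
The group $\bH$ has no characters, so $\Lambda_W$ is $\bH$-fixed whenever $W$ is $\bH$-stable. For $u=gH$ we write $u\mu_H:=g\mu_H$. Connected normal $\Q$-subgroups of a connected group without characters have no characters.

A subgroup is \textbf{observable} if it is the stabilizer of a rational vector. Subgroups without characters are observable, and so are identity components of observable subgroups. Every representation of an observable subgroup is contained in the restriction of a representation of $\bG$. See \cite{BHM}.

\begin{lem}\label{lemRed}
Let $\bM\le\bG$ be connected without characters, and let $V_0$ be a representation of $\bM$ whose kernel is the unipotent radical, with a $\Gamma_M$-stable lattice. There is $C$ with the following property. If $g\in M$, $\delta\le1$, and $gV_0(\Z)$ has no non-zero vector shorter than $\delta$, then $g\in c\Gamma_M$ with $\norm{c}\le C\delta^{-C}$.
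\end{lem}

\begin{proof}
Use reduction theory for a Levi subgroup \cite{Bor}, and the compactness of arithmetic quotients of unipotent groups. They give $g=ktqr\gamma$, where $k$ is bounded, $t$ lies in a fixed $\Q$-split torus, $q$ lies in a finite subset of $\bM(\Q)$, $r$ is a bounded element of the unipotent radical, and $\gamma\in\Gamma_M$. The weight spaces of the torus in $V_0$ are rational, so every weight satisfies $\chi(t)\gg\delta$. The weights have product $1$ and generate the character group. Hence $\norm{t}\ll\delta^{-C}$.
\end{proof}

\subsection{Three quoted theorems}
A function $f\ge0$ is $(C,\alpha)$-\textbf{good} on a set if $\Leb\{x\in B\mid f(x)<\ep\sup_Bf\}\le C\ep^\alpha\Leb(B)$ for all balls $B$ in that set and all $\ep>0$.

\begin{thm}[{\cite[Theorem 5.2]{KM}}]\label{thmKM}
Let $B\subset\R^d$ be a ball, $0<\rho\le1/q$, and let $F:3^qB\to\GL_q(\R)$ be continuous. Suppose that for each rational subspace $W\ne0$ the function $\norm{F(x)\Lambda_W}$ is $(C,\alpha)$-good on $3^qB$ and has supremum at least $\rho$ on $B$. Then the set of $x\in B$ such that $F(x)\Z^q$ has a non-zero vector shorter than $\delta$ has measure $O_{C,\alpha,d,q}((\delta/\rho)^\alpha\Leb(B))$.
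\end{thm}

Replacing $F$ by $(F^tF)^{1/2}$, we may allow $F(x)$ to be any injective linear map into a Euclidean space.

\begin{thm}[{\cite{Rat}, \cite[Proposition 3.2]{Sh91}}]\label{thmRatner}
Let $\bM\le\bG$ be connected without characters, and let $\xi\in\mathfrak m$ be nilpotent. Every $\exp(\R\xi)$-ergodic invariant probability measure on $M/\Gamma_M$ has the form $g\mu_L$, where $g\in M$, $\bL\le\bM$ is a connected $\Q$-subgroup without characters, and $\Ad(g^{-1})\xi\in\mathfrak l$.
\end{thm}

We use Schmidt's subspace theorem in its parametric form, due to Faltings--W\"ustholz. The statement below follows from \cite[Theorem 3 and \S1.3]{BdS}, applied to a single point.

\begin{thm}\label{thmSubspace}
Let $(\lambda_\tau)$ be a one-parameter subgroup of $\GL_q(\R)$ that is diagonal in a basis defined over $\Ralg$. Put $d(W):=\lim_{\tau\to\infty}\tau^{-1}\log\norm{\lambda_\tau\Lambda_W}$, and assume that $d(W)\ge0$ for all rational $W$. Then there is a largest rational subspace $W_0$ with $d(W_0)=0$. Moreover, there is $c>0$ such that for every $\ep>0$ and all large $\tau$,
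\[
\norm{\lambda_\tau w}\ge e^{-\ep\tau}\quad(w\in\Z^q\setminus\{0\}),\qquad
\norm{\lambda_\tau w}\ge e^{c\tau}\quad(w\in\Z^q\setminus W_0).
\]
\end{thm}

\subsection{Functions of bounded complexity}
Let $I\subset\R^d$ be a closed cube. A family of real functions on $I$ has \textbf{bounded complexity} if there are $D$ and a convex complex neighbourhood $\Omega$ of $I$ such that each member $f$ extends holomorphically to $\Omega$ and satisfies $P(x,f(x))=0$ for some polynomial $P\neq0$ of degree at most $D$. The size of $f$ is not restricted. For maps into a vector space or into $G$ we impose this on the coordinates.

By elimination, the property is preserved under sums, products, multiplication by arbitrary constants, partial derivatives, restriction to segments, and composition with a fixed holomorphic algebraic map. The next lemma is a form of the Bernstein inequality for algebraic functions; compare \cite{RY}.

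\begin{lem}\label{lemBC}
Consider a family of bounded complexity.
\begin{enumerate}
\item A sequence in it that is bounded on $I$ has a subsequence converging locally uniformly on $\Omega$ to an algebraic function. Hence suprema over any two fixed closed balls of $\Omega\cap\R^d$ are uniformly comparable.
\item There are $C,\alpha$ and a real neighbourhood of $I$ on which all $|f|$ are $(C,\alpha)$-good.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Normalize the polynomials so that, along a subsequence, $P_n\to P\ne0$. Let $Z$ be the zero set of the leading coefficient of $P$ in the last variable. Let $K\subset\Omega\setminus Z$ be compact, connected and meeting $I$. For $R$ large, $P$ has no zero on $K\times\{|t|=R\}$, and the same holds for $P_n$ when $n$ is large. Since $|f_n|<R$ at a point of $K$, this holds on all of $K$. As $\Omega\setminus Z$ is connected, $(f_n)$ is locally bounded off $Z$. By the maximum principle on discs whose boundary avoids $Z$, it is locally bounded on $\Omega$. Apply Montel's theorem. For the last assertion, normalize the supremum over either ball to be $1$.

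(2) Restrict to a segment, rescale it to $[0,1]$, and normalize the supremum to be $1$. By (1) we get a precompact family with non-zero limit points. By Hurwitz's theorem, $|f|\asymp|p|$ on $[0,1]$ for a polynomial $p$ of bounded degree, and such polynomials are uniformly good. For a ball, integrate along the segments issuing from a point where $|f|$ is maximal.
\end{proof}

\subsection{Charts at infinity}\label{secCharts}
By equivariant resolution of singularities \cite{Kol}, $\bU$ has a smooth projective $\bG\times\bA$-equivariant compactification $\bX$ over $\Q$ such that
\begin{itemize}
\item the boundary is a union of smooth $\Q$-divisors $D_i$ crossing normally;
\item $u\mapsto[uv]$ extends to a morphism $\bX\to\mathbb P(V)$.
\end{itemize}
A \textbf{stratum} is a $\Q$-irreducible component of an intersection of some $D_i$.

Cover $\bX(\R)$ by finitely many open unit boxes in local coordinates $(y,z)\in\R^k\times\R^{d-k}$, in which the boundary is $y_1\cdots y_k=0$. Algebraic points are dense in the real points of each stratum. So we may take the coordinates to be rational functions over $\Ralg$, centred at a point of $\bX(\Ralg)$ and valid on the complex polydisc of radius $2$. Choose a continuous partition of unity whose members $\chi$ are positive exactly on the boxes.

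The space $G/H$ is a finite cover of a component of $\bU(\R)$. A \textbf{chart} is a box, together with an orthant lying in this component and a continuous lift $u(y,z)\in G/H$ of that orthant. We change signs so that the orthant is $y_i>0$, and put $s_i:=-\log y_i$. There are finitely many charts. In each there are integral linear forms $\ell,\kappa$ with
\begin{equation}\label{eqChart}
u(y,z)v=e^{\ell(s)}v_0(y,z),\qquad du=e^{\kappa(s)}\omega_0(y,z)\,ds\,dz.
\end{equation}
Here $du$ is the invariant measure, and $v_0,\omega_0$ are analytic and nowhere zero on the whole polydisc.

\subsection{Degrees}
Fix a chart and $\theta\in\R^k_{\ge0}$. Put
\[
u_{\tau\theta}(x):=u(e^{-\tau\theta_1}x_1,\dots,e^{-\tau\theta_k}x_k,x_{k+1},\dots,x_d).
\]
For large $\tau$ this is defined on any bounded part of the convex set $\Omega_\theta$, given by $x_i>0$ for $i\le k$, and $|x_i|<1$ whenever $i>k$ or $\theta_i=0$. We call $x\in\Omega_\theta$ \textbf{generic} if it avoids a suitable proper analytic subset.

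A regular map $F\neq0$ from $\bU$ to a vector space has a Laurent expansion $\sum_my^mF_m(z)$. Put $\deg_\theta F:=\max\{-\langle m,\theta\rangle\mid F_m\ne0\}$, and let $\ini_\theta F$ be the sum of the terms attaining the maximum. Then
\begin{equation}\label{eqIn}
F(u_{\tau\theta}(x))=e^{\tau\deg_\theta F}\big(\ini_\theta F(x)+o(1)\big)
\end{equation}
locally uniformly on a complex neighbourhood of $\Omega_\theta$. For an $\bH$-fixed vector $w$, let $\deg_\theta w$ be the degree of $u\mapsto uw$. It is additive on tensor products, and $\deg_\theta v=\ell(\theta)$.

The function $-\deg_\theta$ is a monomial valuation. It depends only on the weights $\theta_i>0$, the corresponding divisors, and the geometric component of their intersection through the centre. So it is invariant under the connected group $\bG\times\bA$.

Call $\theta$ \textbf{admissible} if $\deg_\theta F\ge0$ for every non-zero $F\in\Q[\bU]$. Equivalently, every non-zero rational $\bH$-fixed vector, in every representation, has degree at least $0$. Indeed, the translates of $F$ all have the same degree, and they span the coordinates of such a map $u\mapsto uw$. Let $\Sigma$ be the set of admissible $\theta$.

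For each representation $V$, the degree defines a filtration of $V^{\bH}_\R$. It is defined over $\Ralg$, being given by the vanishing of Laurent coefficients. A \textbf{splitting} is a group $\lambda_\tau=\sum_\omega e^{\tau\omega}P_\omega$, where the $P_\omega$ are the projections of a grading that splits the filtration. By \eqref{eqIn},
\begin{equation}\label{eqBeta}
u_{\tau\theta}(x)\circ\lambda_\tau^{-1}\to\beta(x)\in\Hom(V^{\bH}_\R,V_\R).
\end{equation}
Initial terms of different degrees involve different monomials, so $\beta(\cdot)w\not\equiv0$ for $w\ne0$. Hence for every cube $I\subset\Omega_\theta$ and large $\tau$, uniformly in $w$,
\begin{equation}\label{eqNorm}
\sup_{x\in I}\norm{u_{\tau\theta}(x)w}\asymp\norm{\lambda_\tau w}.
\end{equation}
For a rational subspace $W\subset V^{\bH}$ define $d(W)$ as in Theorem \ref{thmSubspace}. It is the sum of the jumps of the induced filtration, counted with multiplicity. For every basis $(e_i)$ of $W_\C$ we have
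\begin{equation}\label{eqD}
\deg_\theta\Lambda_W\le d(W)\le\sum_i\deg_\theta e_i.
\end{equation}
So Theorem \ref{thmSubspace} applies when $\theta$ is admissible. We denote the resulting subspace $W_0\subset V^{\bH}$ by $V^0$.

\begin{lem}\label{lemFinite}
For each $V$ there is a finite set $\mathscr E\subset\Z^k$ with the following property. For each $w\in V^{\bH}_\R$, every exponent $m$ occurring in $u(y,z)w$ is coordinatewise at least some occurring exponent that belongs to $\mathscr E$.
\end{lem}

\begin{proof}
The exponents are bounded below. Let $K_m$ be the space of those $w$ in which no exponent $\le m$ occurs. For each $j$, the set $\{m\mid\dim K_m\le j\}$ has finitely many minimal elements, by Dickson's lemma. Let $\mathscr E$ consist of all these elements. Every $m$ dominates some $m_0\in\mathscr E$ with $K_{m_0}=K_m$. If $m$ is minimal among the exponents occurring in $uw$, then $w\notin K_{m_0}$, which forces $m=m_0$.
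\end{proof}

\section{Outline of the proof}\label{secOutline}

The first result describes the directions at infinity in which integer points can lie.

\begin{prop}\label{propCone}
In each chart there are finitely many non-zero rational $\bH$-fixed vectors $w_j$ with $\Sigma=\{\theta\mid\deg_\theta w_j\ge0\ \text{for all }j\}$. The set $\Sigma$ is a finite union of rational polyhedral cones, and $\ell>0$ on $\Sigma\setminus\{0\}$.
\end{prop}

We can therefore define
\begin{itemize}
\item $\cP:=\{\theta\in\Sigma\mid\ell(\theta)\le1\}$, a finite union of rational polytopes in each chart;
\item $a$, the maximum of $\kappa$ on $\cP$ over all charts;
\item $\cF:=\{\theta\in\cP\mid\kappa(\theta)=a\}$, and $b$, the largest dimension of $\cF$ over all charts.
\end{itemize}

The second result is an equidistribution criterion. Lebesgue measure on $I$ is normalized to have mass one.

\begin{thm}\label{thmCriterion}
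Let $\bM\le\bG$ be connected without characters. Let $\gamma_n\in\Gamma$ satisfy $\bH_n:=\gamma_n\bH\gamma_n^{-1}\subset\bM$, and let $m_n:I\to M$ have bounded complexity. Assume that
\begin{itemize}
\item[$(*)$] for every representation $V$ of $\bG$ and every $R$, if $n$ is large, then each $\bH_n$-fixed $w\in V(\Z)$ with $\sup_I\norm{m_n(x)w}\le R$ is fixed by $\bM$.
\end{itemize}
Then $\nu_n:=\int_I\delta_x\otimes m_n(x)\mu_{H_n}\,dx$ converges to $dx\otimes\mu_M$ on $I\times M/\Gamma_M$.
\end{thm}

The third result is the main one. It describes the translates of $\mu_H$ along every admissible ray. We write $\Delta^\circ$ for the relative interior of a simplex $\Delta$, and $\Omega_\Delta$ for the common value of $\Omega_\theta$, $\theta\in\Delta^\circ$.

\begin{thm}\label{thmRay}
Every finite union of rational polytopes in $\Sigma$ has a triangulation with the following property. Each simplex $\Delta$ carries an algebraic flat $(\bM,\bN,\lambda,\Delta)$ with $\bH\subset\bM$, and a map $c:\Omega_\Delta\to G/M$, defined and continuous at generic points. Let $\phi\in C_c(G/\Gamma)$, and let $\psi\in L^1(\Omega_\Delta)$ have bounded support. Then
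\[
\Psi(n):=\int\psi(x)\,\big(c(x)n\mu_M\big)(\phi)\,dx\qquad(n\in N)
\]
defines an element of $C_0(Y)$, and for every $\theta\in\Delta^\circ$,
\[
\int\psi(x)\,\big(u_{\tau\theta}(x)\mu_H\big)(\phi)\,dx-\Psi(\lambda(\tau\theta))\to0\qquad(\tau\to\infty).
\]
\end{thm}

To prove Theorem \ref{thmMain}, we show that most points of norm at most $T$ have $s$-coordinate at bounded distance from $(\log T)\cF$. We then count these points with Theorem \ref{thmRay}.

\section{Non-divergence and equidistribution}\label{secEqui}

\subsection{A non-divergence criterion for families}

\begin{prop}\label{propNondiv}
Fix a representation $V$ of $\bG$, a family of bounded complexity of maps $F:I\to\Hom(V_\R,\R^p)$, and $\ep>0$. There is $\delta>0$ with the following property. Let $F$ belong to the family and let $r>0$. Let $E\subset V$ be an $\bH$-stable rational subspace on which $F(x)$ is injective for all $x\in\Omega\cap\R^d$. Suppose that
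\[
\sup_I\norm{F(x)\Lambda_W}\ge r^{\dim W}\quad\text{for all $\bH$-stable rational }W\subset E,\ W\neq0.
\]
Then, outside a set of pairs $(x,h\Gamma_H)$ of $dx\otimes\mu_H$-measure less than $\ep$, the lattice $F(x)hE(\Z)$ has no non-zero vector shorter than $\delta r$.
\end{prop}

\begin{proof}
By scaling we assume $r=1$. Up to measure $\ep/2$, the space $H/\Gamma_H$ is covered by finitely many algebraic local parametrizations $h:I'\to H$. Fix one, and for rational $W\subset E$ put
\[
\varphi(W):=\log\sup_{I\times I'}\norm{F(x)h(x')\Lambda_W},\qquad\varphi(0):=0.
\]
Thus $\varphi\ge0$ on $\bH$-stable subspaces. By Lemma \ref{lemBC} and Theorem \ref{thmKM}, applied on finitely many small balls, it suffices to bound $\varphi$ from below independently of $F$ and $E$.

At each point, covolumes satisfy $\norm{W\cap W'}\norm{W+W'}\le\norm{W}\norm{W'}$. By goodness, there is a point where both factors on the left are comparable to their suprema. Hence, for a uniform $C$,
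\[
\varphi(W\cap W')+\varphi(W+W')\le\varphi(W)+\varphi(W')+C.
\]
Fix a finite set $\Xi\subset\bH(\Q)$ spanning the same subspace of $\End(V)$ as $\bH$. Let $\xi\in\Xi$. Then $\Lambda_{\xi W}$ is a bounded multiple of $\xi\Lambda_W$. Since $h(I')$ is Zariski dense in $\bH$, the operator $h(x')\xi$ on $\wedge^\bullet V$ is a bounded linear combination of finitely many fixed operators $h(x'_i)$. So, after enlarging $C$, we have $\varphi(\xi W)\le\varphi(W)+C$.

Put $q:=\dim V$ and $\tilde\varphi(W):=\varphi(W)+(C+1)\dim W\,(q-\dim W)$. As $F$ is injective on $E$, the function $\tilde\varphi$ attains its minimum at some $W$. If $W':=\xi W\ne W$ for some $\xi\in\Xi$, then
\[
\tilde\varphi(W\cap W')+\tilde\varphi(W+W')\le2\tilde\varphi(W)+2C-2(C+1),
\]
which is impossible. So $W$ is $\bH$-stable. Hence $\tilde\varphi\ge0$ everywhere, and $\varphi\ge-(C+1)q^2$.
\end{proof}

Replace $F$ by $F\gamma$ and $E$ by $\gamma^{-1}E$. This shows that the proposition holds for all groups $\gamma\bH\gamma^{-1}$, $\gamma\in\Gamma$, with one $\delta$.

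\subsection{Proof of Theorem \ref{thmCriterion}}

\begin{proof}
\emph{Step 1: tightness.} Realize the representation $V_0$ of Lemma \ref{lemRed} as a subspace $E$ of a representation of $\bG$. Let $n$ be large and let $W\subset E$ be $\bH_n$-stable. By $(*)$, either $\sup_I\norm{m_n\Lambda_W}>1$, or $\Lambda_W$ is $\bM$-fixed and $\norm{m_n\Lambda_W}=\norm{\Lambda_W}\gg1$. By Proposition \ref{propNondiv} and Lemma \ref{lemRed}, the sequence $(\nu_n)$ is tight.

Pass to a subsequence converging to $\nu=\int\delta_x\otimes\nu_x\,dx$. Let $\bC$ be the largest connected normal $\Q$-subgroup of $\bM$ such that $\nu$ is $C$-invariant. For a test function $\phi$ put $\phi_C(g\Gamma_M):=(g\mu_C)(\phi)$. Then $\nu_x(\phi_C)=\nu_x(\phi)$ for almost every $x$. Fix a basis $(\xi_j)$ of $\mathfrak h$ consisting of integral vectors, and consider the maps
\begin{equation}\label{eqFields}
(\partial_im_n)m_n^{-1},\qquad\Ad(m_n\gamma_n)\xi_j
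\end{equation}
from $I$ to $\mathfrak m/\mathfrak c$. They have bounded complexity.

\emph{Step 2: the maps \eqref{eqFields} are bounded along a subsequence.} Then $m_n(x)m_n(x')^{-1}$ is bounded in $\bM/\bC$. By tightness there are $x_n\in I$ and bounded $h_n\in H$ with
\[
m_n(x_n)\gamma_nh_n\gamma_n^{-1}=k_n\delta_n,\qquad k_n\in M\text{ bounded},\quad\delta_n\in\Gamma_M.
\]
The integral vectors $\Ad(\delta_n\gamma_n)\xi_j$ are bounded modulo $\mathfrak c$. So $\bH':=\delta_n\bH_n\delta_n^{-1}\bC$ is constant along a subsequence. Let $w'$ be an integral vector with stabilizer $\bH'$. Then $w_n:=\delta_n^{-1}w'$ is fixed by $\bH_n\bC$, and $m_n(x_n)w_n=k_nw'$. Thus $\sup_I\norm{m_nw_n}$ is bounded, and $(*)$ gives $\bH_n\bC=\bM$. Therefore $(m_n(x)\mu_{H_n})(\phi_C)=\mu_M(\phi)$, and $\nu=dx\otimes\mu_M$, as required.

It remains to exclude the other case. So assume that one of the maps \eqref{eqFields}, say $\zeta_n$, has $\rho_n:=\sup_I\norm{\zeta_n}\to\infty$. By Lemma \ref{lemBC} we may assume that $\zeta_n/\rho_n$ converges to an algebraic map $\zeta\not\equiv0$.

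\emph{Step 3: unipotent invariance.} Each $\zeta(x)$ is nilpotent. For the second kind of map this holds because the eigenvalues of $\zeta_n(x)$ are bounded. For the first kind, work in $\bM/\bC$. By the defining differential equation,
\[
m_n(x+te_i/\rho_n)\,m_n(x)^{-1}\to\exp(t\zeta(x))
\]
locally uniformly in $t\in\C$. The left side is algebraic in $t$ of bounded degree. So the right side is entire and algebraic, hence polynomial.

Let $\phi$ and $\psi$ be smooth and compactly supported, in $M/\Gamma_M$ and in the interior of $I$ respectively. The function $\phi_C$ has bounded derivatives and is killed by $\mathfrak c$. The integral $\int\psi(x)\,\zeta_n(x)\phi_C\,d\nu_n$ vanishes for the second kind of map. For the first kind it is bounded, by integration by parts. Divide by $\rho_n$ and pass to the limit. We find that almost every $\nu_x$ is invariant under $\exp(\R\xi)$, for every lift $\xi\in\mathfrak m$ of $\zeta(x)$. By the Jordan decomposition there is a nilpotent lift $\xi_x$.

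\emph{Step 4: avoidance.} Let $\bM_1\supsetneq\bC$ be the smallest connected normal $\Q$-subgroup of $\bM$ containing $\bC$ whose Lie algebra contains all $\xi_x$. Let $V$ be a representation of $\bM/\bC$. We claim:
\[
\text{for $\nu$-a.e. $(x,g\Gamma_M)$, every $w\in V(\Q)$ with $\zeta(x)gw=0$ is fixed by $\bM_1$.}
\]
Realize $E:=V/V^{\bM_1}$ inside a representation of $\bG$. Each $\zeta(x)$ induces a map $E\to V$. For $K>0$ put
\[
J_K(x):=(\mathrm{id},K\zeta(x)):E\to E\oplus V.
\]
The maps $J_Km_n$ have bounded complexity, uniformly in $K$ and $n$. Fix $\ep$ and $R$. Take $\delta$ from Proposition \ref{propNondiv}, and put $r:=R/\delta$.

Suppose that $W\subset E$ is non-zero and $\bH_n$-stable, and that $\sup_I\norm{J_Km_n\Lambda_W}<r^{\dim W}$. Then also $\sup_I\norm{m_n\Lambda_W}<r^{\dim W}$. For $n\ge n_0$, with $n_0$ independent of $K$, condition $(*)$ shows that $\Lambda_W$ is $\bM$-fixed. So $W$ is $\bM$-stable and belongs to a finite set independent of $K$ and $n$. Moreover
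\[
\norm{J_K(x)m_n(x)\Lambda_W}=\norm{J_K(x)\Lambda_W}\ge K\,\norm{\zeta(x)|_W}\,\norm{\Lambda_W}.
\]
Now $\zeta(\cdot)|_W\not\equiv0$. Otherwise all $\zeta(x)$ would kill the $\bM$-stable preimage of $W$ in $V$, and $\bM_1$ would act trivially on it. So for $K$ large no such $W$ exists.

By Proposition \ref{propNondiv}, the open set of $(x,g\Gamma_M)$ for which $J_K(x)gE(\Z)$ has a non-zero vector shorter than $R$ has $\nu_n$-measure less than $\ep$. Hence its $\nu$-measure is at most $\ep$. It contains all points admitting a non-zero $\bar w\in E(\Z)$ with $\zeta(x)g\bar w=0$ and $\norm{g\bar w}<R$. As $\ep$ and $R$ are arbitrary, the claim follows.

\emph{Step 5: conclusion.} There are countably many representations, so the claim holds for all of them at once. Decompose $\nu_x$ into ergodic components for $\exp(\R\xi_x)$. By Theorem \ref{thmRatner} each has the form $g\mu_L$. Choose a rational vector $w$ with stabilizer $\bL\bC$ in a representation of $\bM/\bC$. Then $\zeta(x)g'w=0$ for all $g'\in gL$. By the claim, $\bM_1\subset\bL\bC$ for almost every component. The average of $g\mu_L$ over $C$-orbits is $g\mu_{LC}$, which is then $M_1$-invariant. So $\nu$ is $M_1$-invariant, contradicting the choice of $\bC$.
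\end{proof}

\section{Translates along a ray}\label{secRay}

Fix a chart and $\theta\in\R^k_{\ge0}$. We write $u_\tau:=u_{\tau\theta}$ and $\deg:=\deg_\theta$.

\subsection{Proof of Proposition \ref{propCone}}

\begin{lem}\label{lemLift}
Every generic $x_0$ is the centre of a cube $I$ on which, for large $\tau$, there are maps $g_\tau:I\to G$ of bounded complexity with $g_\tau(x)H=u_\tau(x)$.
\end{lem}

\begin{proof}
Choose a semialgebraic section $\varsigma$ of the orbit map from $G$ onto its image in $\bU(\R)$. There is a non-zero $F\in\R[\bU]$ such that, where $F\ne0$, the section is continuous and its coordinates are roots of fixed polynomials over $\R[\bU]$ with non-vanishing leading coefficient and discriminant. So $\varsigma$ continues analytically along all paths in $\bU(\C)\setminus\{F=0\}$.

If $\ini_\theta F(x_0)\ne0$, then by \eqref{eqIn} the function $F\circ u_\tau$ has no zero on a fixed complex ball around $x_0$. Hence $\varsigma\circ u_\tau$ extends holomorphically to this ball. It is a fixed algebraic map composed with a linear one, so its degree is bounded. Multiply it on the right by a constant element of $\bH(\R)\cap G$ to land on the correct sheet.
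\end{proof}

\begin{lem}\label{lemOrbit}
Let $\theta$ be admissible, and let $w$ be a rational $\bH$-fixed vector of degree $0$. For generic $x$, the vector $u_\tau(x)w$ converges to a point of $Gw$.
\end{lem}

\begin{proof}
The limit $p(x)$ exists by \eqref{eqIn}. Choose a rational polynomial $P$ that vanishes on $\overline{\bG w}\setminus\bG w$ but not at $w$. The function $u\mapsto P(uw)$ has degree at least $0$, so $P\circ p\not\equiv0$. Thus $p(x)\in\bG(\C)w$ for generic $x$. Finally, $Gw$ is closed in the set of real points of $\bG w$.
\end{proof}

Let $V_0$ be as in Lemma \ref{lemRed} for $\bG$. Put $V_1:=\wedge^\bullet V_0$ and $V_2:=\wedge^\bullet V_1$.

\begin{lem}\label{lemRec}
Suppose that all non-zero rational vectors of $V_2^{\bH}$ have degree at least $0$. Let $I$ be as in Lemma \ref{lemLift} and let $\ep>0$. For large $\tau$, at least half of $I\times H/\Gamma_H$ consists of pairs with $g_\tau(x)h\in c\Gamma$ for some $\norm{c}\le e^{\ep\tau}$. In particular $\theta$ is admissible.
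\end{lem}

\begin{proof}
By \eqref{eqD}, Theorem \ref{thmSubspace} applies to $V_1^{\bH}$. With \eqref{eqNorm} it gives $\sup_I\norm{g_\tau\Lambda_W}\ge e^{-\ep'\tau}$ for all $\bH$-stable $W\subset V_0$, for any fixed $\ep'>0$. The first assertion follows from Proposition \ref{propNondiv} and Lemma \ref{lemRed}. It implies $\sup_I\norm{u_\tau w}\gg e^{-O(\ep)\tau}$ for every non-zero integral $\bH$-fixed $w$ in any representation. So $\deg w\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propCone}]
By Lemma \ref{lemFinite}, the rational vectors of $V_2^{\bH}$ give only finitely many functions $\theta\mapsto\deg_\theta w$. Each is a maximum of finitely many integral linear forms. With Lemma \ref{lemRec}, this proves the first two assertions.

Let $\theta\in\Sigma$. Then $\ell(\theta)=\deg v\ge0$. Suppose that equality holds. By Lemma \ref{lemOrbit}, for generic $x$ the image of $u_\tau(x)$ is bounded in $\bG v$, hence in its finite cover $\bG/\bS$. So all $\bS$-fixed vectors have degree at most $0$.

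Let $(\chi_i)$ be a basis of the characters of $\bS$. As $\bS$ is observable, there are rational eigenvectors $w_i^\pm$ with characters $\chi_i^{\pm1}$. Their degrees are non-negative, and $w_i^+\otimes w_i^-$ is $\bS$-fixed. So all $w_i^\pm$ have degree $0$. The stabilizer of the tuple $(v,(w_i^\pm)_i)$ has identity component $\bH$. By Lemma \ref{lemOrbit}, $u_\tau(x)$ is bounded in $\bU(\R)$, which means that $\theta=0$.
\end{proof}

\subsection{The subgroup attached to a ray}
Let $\theta$ be admissible. We define
\begin{itemize}
\item $\bM\supset\bH$, the subgroup fixing $V^0$ pointwise for every representation $V$;
\item $W:=V^0$, for one $V$ such that $\bM$ is the pointwise stabilizer of $V^0$ (such a $V$ exists, by Noetherianity and taking direct sums);
\item $\bN$, the stabilizer of $\Lambda_W$, and $\overline\bN:=\bN/\bM\subset\SL(W)$.
\end{itemize}
The torus $\bA$ acts on $V^{\bH}$ and preserves the filtration. Hence it preserves $W$ and normalizes $\overline\bN$. Since $d(W)=0$, every splitting on $W$ has determinant $1$, and $\deg\Lambda_W=0$ by \eqref{eqD}.

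\begin{lem}\label{lemSplit}
The filtration of $W_\R$ has a splitting $\lambda_\tau$ that lies in $\overline\bN$, commutes with $\bA$, and whose projections are defined over $\Ralg$.
\end{lem}

\begin{proof}
Start with any splitting $\lambda_\tau$, and put $B:=\overline\bN(\R)$. Fix a generic $x$. By Lemma \ref{lemOrbit} there is a convergent family $c_\tau\in G$ with $c_\tau\Lambda_W=u_\tau(x)\Lambda_W$. Then $n_\tau:=c_\tau^{-1}u_\tau(x)|_W$ lies in $B$. By \eqref{eqBeta},
\begin{equation}\label{eqN}
n_\tau=k_\tau\lambda_\tau,\qquad k_\tau\to k\in\SL(W_\R).
\end{equation}
Hence $\lambda'_t:=k\lambda_tk^{-1}=\lim_\tau n_{\tau+t}n_\tau^{-1}$ lies in $B$. In $\SL(W_\R)/B$ we have
\[
\lambda'_\tau kB=kk_\tau^{-1}B\to B.
\]
The exponential map on an $\Ad(\lambda')$-stable complement of the Lie algebra of $B$ linearizes the action of $\lambda'$ near the fixed point $B$. It follows that $k=\exp(Z)n_0$, with $n_0\in B$ and $\Ad(\lambda'_\tau)Z\to0$.

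Put $\lambda'':=n_0^{-1}\lambda'n_0\subset B$ and $p:=n_0^{-1}k$. Then $\lambda=p^{-1}\lambda''p$, and $p$ is contracted by $\lambda''$. So $\lambda_\tau(\lambda''_\tau)^{-1}\to p^{-1}$, and $\lambda''$ splits the same filtration.

The stabilizer of the filtration in the group generated by $\overline\bN$ and $\bA$ contains both $\lambda''$ and $\bA$. Its maximal $\R$-split tori are conjugate. So, after a conjugation, $\lambda''$ commutes with $\bA$.

Finally, the Zariski closure of $\{(e^{\tau\omega})_\omega\}_\tau$ is a split $\Q$-torus $\mathbf T$. Consider the conditions that the $P_\omega$ split the filtration and commute with $\bA$, and that $\sum t_\omega P_\omega\in\overline\bN$ for all $t\in\mathbf T$. They are semialgebraic over $\Ralg$ and have a real solution. So they have a solution over $\Ralg$.
\end{proof}

We lift this splitting to a one-parameter subgroup of an $\Ralg$-split torus of $\bN$, still denoted by $\lambda_\tau$.

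\begin{lem}\label{lemDecomp}
For generic $x$, the point $u_\tau(x)\lambda_\tau^{-1}M$ converges in $G/M$ to a point $c(x)$. On a small cube $I$ around a generic point,
\begin{equation}\label{eqDecomp}
g_\tau(x)=c_\tau(x)\,\lambda_\tau\,m_\tau(x),
\end{equation}
where $c_\tau:I\to G$ converges uniformly to a lift of $c$, and $m_\tau:I\to M$ has bounded complexity.
\end{lem}

\begin{proof}
Let $\iota:W\to V$ be the inclusion, so that $\bG\iota\cong\bG/\bM$. The points $u_\tau(x)\lambda_\tau^{-1}\iota\in G\iota$ converge to $\beta(x)\iota$. Now that $\lambda_\tau|_W\in B$, the limit $k$ in \eqref{eqN} lies in $B$. So for generic $x$ the limit $\beta(x)\iota$ lies in $\bG(\C)\iota$, and hence in $G\iota$. As $\tau$ varies continuously, the convergence lifts to the finite cover $G/M$.

Let $\varsigma$ be a local algebraic section of $\bG\to\bG\iota$, real on real points, with $\varsigma(\beta(x_0)\iota)M=c(x_0)$. Put $c_\tau(x):=\varsigma(u_\tau(x)\lambda_\tau^{-1}\iota)$. The convergence \eqref{eqBeta} holds on a complex neighbourhood of $x_0$, so these maps have bounded complexity. Define $m_\tau$ by \eqref{eqDecomp}.
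\end{proof}

\begin{lem}\label{lemM}
The group $\bM$ is connected and has no characters. There is a representation $V_*$, independent of $\theta$, such that $\bM$ is the pointwise stabilizer of $V_*^0$.
\end{lem}

\begin{proof}
Let $\bL\subset\bM$ be the subgroup generated by the unipotent elements of $\bM(\C)$, and put $\bM':=\bH\bL$. This is a connected $\Q$-group without characters. By rigidity of tori, $\bN^\circ$ centralizes the torus $\bM^\circ/\bL$. So it normalizes $\bM'$, and it preserves the space $E$ of $\bM'$-fixed vectors in any representation $V'$.

We claim that $E\subset V'^0$. The vector $\Lambda_E$ is an eigenvector of $\bN^\circ$. As $\bN^\circ$ is observable, there is a rational eigenvector $\Lambda'$ with the inverse character. Both are $\bH$-fixed. By \eqref{eqDecomp}, $\Lambda_E\otimes\Lambda'$ has degree $0$. Since both degrees are non-negative, $\deg\Lambda_E=0$.

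The groups $\lambda$ and $M$ act on $E_\C$ by commuting semisimple operators. Let $(e_i)$ be a common eigenbasis. By \eqref{eqDecomp}, $\prod_i\norm{u_\tau(x)e_i}\asymp\norm{u_\tau(x)\Lambda_E}$. Taking $x$ generic, we get $\sum_i\deg e_i=0$. So $d(E)=0$ by \eqref{eqD}, and the claim follows.

Choose $V'$ to contain a rational vector with stabilizer $\bM'$. The claim shows that $\bM=\bM'$, and that any such $V'$ may serve as $V_*$. It remains to choose $V'$ independently of $\theta$.

Over $\C$, the group $\bL$ is a product of at most $2\dim\bG$ unipotent one-parameter subgroups. So $\bM$ is the image of $\bH\times\mathbb A^{2\dim\bG}$ under a polynomial map of bounded degree. It is therefore cut out by polynomials of degree at most $D$, with $D$ depending only on $\bG$ and $\bH$. The wedge product of a basis of the polynomials of degree at most $D$ vanishing on $\bM$ has stabilizer $\bM$. We may thus take $V_*:=\wedge^\bullet\Q[\bG]_{\le D}$.
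\end{proof}

\subsection{Proof of Theorem \ref{thmRay}}

\begin{proof}
\emph{Step 1: the flat.} Let $\mathscr E$ be the set given by Lemma \ref{lemFinite} for $V_*$. Triangulate so that the ordering of the numbers $\langle m,\theta\rangle$, $m\in\mathscr E$, ties included, is constant on each open simplex $\Delta^\circ$. On $\Delta^\circ$ the filtration of $V_*^{\bH}$ is then a constant flag, its jumps are linear in $\theta$, and the initial terms are constant.

Each $d(E)$ is linear and non-negative on $\Delta^\circ$, so it vanishes everywhere or nowhere. Thus $W:=V_*^0$, $\bM$ and $\bN$ are constant on $\Delta^\circ$. Apply Lemma \ref{lemSplit} to a point $\theta\in\Delta^\circ$ lying on no rational hyperplane that does not contain $\Delta$. For $s$ in the linear span of $\Delta$, put $\lambda(s):=\sum e^{\omega(s)}P_\omega$, where the jumps $\omega$ are viewed as linear forms.

By the choice of $\theta$, this group lies in the Zariski closure of $\lambda_\tau$, hence in an $\Ralg$-split torus of $\overline\bN$. We lift it to $\bN$. For every $\theta\in\Delta^\circ$, the group $\lambda(\tau\theta)$ is a splitting as in Lemma \ref{lemSplit}. The limit $\beta$ does not depend on $\theta$, and the convergence is locally uniform in $\theta$. So $c(x)$ does not depend on $\theta$ either.

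\emph{Step 2: the function $\Psi$.} Since $\Gamma\Lambda_W$ is discrete, the map $N/\Gamma_N\to G/\Gamma$ is proper. So as $n\to\infty$ in $Y$, the whole set $nM\Gamma/\Gamma$ leaves every compact set. By dominated convergence, $\Psi\in C_0(Y)$.

\emph{Step 3: equidistribution.} Fix $\theta\in\Delta^\circ$. By approximation in $L^1$, we may assume that $\psi$ is continuous and supported in a cube $I$ as in Lemma \ref{lemDecomp}. It suffices to prove the convergence along a subsequence of any sequence $\tau_n\to\infty$.

If $\lambda(\tau_n\theta)\to\infty$ in $Y$, both terms tend to $0$, by Step 2 and \eqref{eqDecomp}. Otherwise we may write $\lambda(\tau_n\theta)=k_n\gamma_nm'_n$, with $k_n\to k$ in $N$, $\gamma_n\in\Gamma_N$ and $m'_n\in M$. Put
\[
\bH_n:=\gamma_n\bH\gamma_n^{-1},\qquad\tilde m_n(x):=\gamma_nm'_nm_{\tau_n}(x)\gamma_n^{-1}.
\]
These maps have bounded complexity, and $u_{\tau_n}(x)\mu_H=c_{\tau_n}(x)k_n\tilde m_n(x)\mu_{H_n}$.

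We check $(*)$. Let $w$ be integral and $\bH_n$-fixed, with $\sup_I\norm{\tilde m_nw}\le R$. Then $\gamma_n^{-1}w$ is integral and $\bH$-fixed, and $\sup_I\norm{u_{\tau_n}\gamma_n^{-1}w}\ll R$. By \eqref{eqNorm} and Theorem \ref{thmSubspace}, $\gamma_n^{-1}w$ lies in the subspace $V^0$ of its representation once $n$ is large. So it is fixed by $\bM$, and so is $w$.

By Theorem \ref{thmCriterion}, the first term tends to $\Psi(k)$. The second term is $\Psi(k_n)$, which has the same limit.
\end{proof}

\section{Counting}\label{secCount}

Put $\tau:=\log T$ and $\cD:=\Gamma H/H\subset G/H$. The map $u\mapsto uv$ sends $\cD$ onto $\Gamma v$, with fibres of constant finite size. So it suffices to study $\sum_{u\in\cD}\chi(u)f(uv/T)$, summed over the points of one chart.

For $\phi\in C_c(G)$ put $\bar\phi(g\Gamma):=\sum_{\gamma\in\Gamma}\phi(g\gamma)$. With $du$ suitably normalized, unfolding gives
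\begin{equation}\label{eqUnfold}
\int_G\phi(g)\sum_{u\in\cD}F(gu)\,dg=\int_{G/H}F(u)\,(u\mu_H)(\bar\phi)\,du.
\end{equation}
The group $G$ preserves each boundary divisor. Hence, as $g\to1$, the coordinates $(s,z)$ of $gu$ tend to those of $u$, uniformly on the chart.

\subsection{Localization}

\begin{lem}\label{lemLocal}
There is $c>0$ with the following property. For each $C$, the number of $u\in\cD$ in the chart with $\norm{uv}\le CT$ and $|s(u)-s|\le1$ is
\[
\ll_C e^{a\tau-c\dist(s,\tau\cF)}.
\]
If $\cF$ is empty, the chart contains $O_C(T^{a-c})$ points with $\norm{uv}\le CT$.
\end{lem}

\begin{proof}
Apply \eqref{eqUnfold} with a fixed $\phi$ of small support. By \eqref{eqChart}, the number of $u\in\cD$ with $|s(u)-s|\le1$ is
\begin{equation}\label{eqBox}
\ll e^{\kappa(s)}.
\end{equation}
The same bound holds in a slightly enlarged box.

Let $w_j$ be as in Proposition \ref{propCone}. For $u\in\cD$ the vectors $uw_j$ are non-zero and lie in fixed lattices. With Lemma \ref{lemFinite} this gives $1\ll\norm{uw_j}\ll\exp(\deg_{s(u)}w_j)$. So $s(u)$ lies in a fixed finite union of polyhedra whose recession cones are contained in $\Sigma$. In particular $\dist(s(u),\Sigma)\ll1$.

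If also $\norm{uv}\le CT$, then $\ell(s(u))\le\tau+O(1)$, and so $\dist(s(u),\tau\cP)\ll1$. Since $\cP$ is a finite union of polytopes, $a-\kappa\ge c\dist(\cdot,\cF)$ on $\cP$. If $\cF$ is empty, then $a-\kappa\ge2c$ on $\cP$ for some $c>0$. Combine these bounds with \eqref{eqBox}.
\end{proof}

\subsection{Proof of Theorem \ref{thmMain}}

\begin{proof}
Triangulate $\cF$ as in Theorem \ref{thmRay}. The flats of the theorem are those attached to the $b$-dimensional simplices, in all charts. Fix such a simplex $\Delta$.

Write $t=t^\parallel+t^\perp$ for the decomposition of $t\in\R^k$ into components parallel and orthogonal to $\Delta$. Put $\eta_R(t):=\eta(t^\parallel)\eta^\perp_R(t^\perp)$. Here $\eta\ge0$ is continuous and compactly supported, with integral $1$ and $\eta(0)>0$. The function $\eta_R^\perp$ is continuous with values in $[0,1]$, equals $1$ on the ball of radius $R$, and vanishes outside the ball of radius $R+1$. For $\theta\in\Delta^\circ$ define
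\[
F(u):=\chi(u)\,\eta_R(s(u)-\tau\theta)\,f(uv/T),\qquad
n_R(\theta,\tau):=e^{-a\tau}\sum_{u\in\cD}F(u).
\]
Let $n_{R,\phi}(\theta,\tau)$ be $e^{-a\tau}$ times either side of \eqref{eqUnfold}. By \eqref{eqBox}, $n_R$ is bounded for fixed $R$.

\emph{Step 1: reduction to $n_R$.} Consider the function $\sum_\Delta\tau^b\int_\Delta\eta_R(s-\tau\theta)\,d\theta$ of $s$. It is bounded. Outside an $O_R(1)$-neighbourhood of the $\tau$-dilate of the $(b-1)$-skeleton of $\cF$, it is at most $1$, and equals $1$ where $\dist(s,\tau\cF)\le R$. By Lemma \ref{lemLocal}, that neighbourhood contributes $O_R(e^{a\tau}\tau^{b-1})$. The points with $\dist(s,\tau\cF)>R$ contribute $O(e^{a\tau}\tau^be^{-cR/2})$. Thus
\begin{equation}\label{eqSum}
\sum_{u\in\cD}\chi(u)f(uv/T)=e^{a\tau}\tau^b\Big(\sum_\Delta\int_\Delta n_R(\theta,\tau)\,d\theta+O(e^{-cR/2})+o(1)\Big).
\end{equation}

\emph{Step 2: a complete space.} For bounded functions $n(\theta,\tau)$ put
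\[
|n|:=\sup_{\theta\in\Delta^\circ}\limsup_{\tau\to\infty}|n(\theta,\tau)|.
\]
For $\Psi\in C_0(Y)$ put $\hat\Psi(\theta,\tau):=\Psi(\lambda(\tau\theta))$. Let $Y_\infty$ be the closure of the set of accumulation points of the rays $\lambda(\tau\theta)$, $\theta\in\Delta^\circ$. Then $|\hat\Psi|=\sup_{Y_\infty}|\Psi|$. By the Tietze extension theorem, the functions $\hat\Psi$ form a complete space for this seminorm. Hence so does the space $\mathscr A$ of functions at distance zero from some $\hat\Psi$.

\emph{Step 3: $n_{R,\phi}\in\mathscr A$.} Substitute $u=u_{\tau\theta}(x)$, and put $t_i:=-\log x_i$ for $i\le k$. By \eqref{eqChart} and $\kappa(\theta)=a$,
\[
n_{R,\phi}(\theta,\tau)=\int\psi_{\theta,\tau}(x)\,(u_{\tau\theta}(x)\mu_H)(\bar\phi)\,dx,
\]
where
\[
\psi_{\theta,\tau}(x)=\frac{\eta_R(t)e^{\kappa(t)}}{x_1\cdots x_k}\,(\chi\omega_0)(x')\,f\big(e^{(\ell(\theta)-1)\tau+\ell(t)}v_0(x')\big).
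\]
Here $x'$ is obtained from $x$ by multiplying $x_i$ by $e^{-\tau\theta_i}$ for $i\le k$.

The set $\{i\mid\theta_i=0\}$ is constant on $\Delta^\circ$, and on $\Delta^\circ$ either $\ell\equiv1$ or $\ell<1$. So $\psi_{\theta,\tau}$ converges in $L^1$ to a function $\psi$ of bounded support that does not depend on $\theta$. By Theorem \ref{thmRay}, $n_{R,\phi}\in\mathscr A$.

\emph{Step 4: proof of (1).} Let $\phi\ge0$ have integral $1$ and support shrinking to the identity. Then $F(gu)-F(u)\to0$ uniformly for $g$ in the support of $\phi$. So $|n_R-n_{R,\phi}|\to0$ by \eqref{eqBox}, and $n_R\in\mathscr A$.

For $\theta\in\Delta^\circ$ and bounded $t$, we have $\dist(\tau\theta+t,\tau\cF)=|t^\perp|$ once $\tau$ is large. So Lemma \ref{lemLocal} gives $|n_R-n_{R'}|\ll e^{-cR/2}$ for $R'>R$. Hence there is $\Psi\in C_0(Y)$ with $|n_R-\hat\Psi|\to0$ as $R\to\infty$. By Fatou's lemma,
\[
\limsup_{\tau\to\infty}\int_\Delta|n_R(\theta,\tau)-\Psi(\lambda(\tau\theta))|\,d\theta\le\Leb(\Delta)\,|n_R-\hat\Psi|.
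\]
Insert this in \eqref{eqSum} and let $R\to\infty$. This proves (1), after rescaling each $\Psi$ by a constant.

\emph{Step 5: proof of (2).} Take $R=1$, and let $f\ge0$ be positive on a large ball. Then $\psi\ge0$, and $\psi\not\equiv0$ because $\chi$ is positive on the box. Choose $\phi\ge0$ positive on so large a set that the function $\Psi$ of Theorem \ref{thmRay}, formed with $\psi$ and $\bar\phi$, is positive on $K$. For $C$ depending on $f$ and $\phi$, the left side of \eqref{eqUnfold} gives
\[
\cN(CT)\gg e^{a\tau}\tau^b\int_\Delta n_{1,\phi}(\theta,\tau)\,d\theta\gg e^{a\tau}\tau^b\big(\sigma_T(K)-o(1)\big).\qedhere
\]
\end{proof}

\begin{rmk}\label{rmkExp}
One always has $\log\cN(T)/\log T\to a$. The upper bound follows from (1). For the lower bound apply Lemma \ref{lemRec} to some $\theta\in\cF$. The elements $g_\tau(x)h\Gamma_H$ that it provides fill a subset of $G/\Gamma_H$ of measure $\gg e^{a\tau}$. Each has the form $c\gamma\Gamma_H$ with $\norm{c}\le e^{\ep\tau}$, and then $\norm{\gamma v}\ll e^{(1+O(\ep))\tau}$. One coset $\gamma\Gamma_H$ accounts for measure at most $e^{O(\ep)\tau}$. So $\cN(e^{(1+O(\ep))\tau})\gg e^{(a-O(\ep))\tau}$.
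\end{rmk}

\section{Special cases and an example}\label{secCases}

\subsection{Proof of the corollaries}
We use the notation of Section \ref{secRay}. Let $\bZ$ be the identity component of the centralizer of $\bA$ in $\overline\bN$. It is a $\Q$-group, and it contains $\lambda|_W$ by Lemma \ref{lemSplit}.

\begin{proof}[Proof of Corollary \ref{coroAP}]
We first show that $\bZ$ is a torus. Suppose that $t\in\bS(\C)$ is regular semisimple. Then $t$ normalizes $\bN$ and $\bM$. The Lie algebra of $\bZ$ lies in the image of $\mathfrak n^t\subset\mathfrak g^t$, which consists of commuting semisimple elements.

Suppose instead that $\bG v$ is spherical. Over $\overline\Q$, in each irreducible representation $V_i$ every eigenspace $(V_i)_\chi$ of $\bS$ has dimension at most one \cite{VK}. The space $W=V_*^{\bM}$ is stable under $\bA$ and $\End_{\bG}(V_*)$. So it is a sum of blocks $(V_i)_\chi\otimes\Hom_{\bG}(V_i,V_*)$. The group $\bZ$ commutes with both actions, so it acts on each block by scalars.

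Now decompose $W$ into rational $\bZ$-isotypic subspaces $W_i$. The numbers $d(W_i)$ are non-negative and have sum $d(W)=0$. So $\det\lambda|_{W_i}=1$ for all $i$. These determinants generate a subgroup of finite index in the group of $\Q$-characters of $\bZ$. Hence $\lambda$ lies in the anisotropic part of $\bZ$, and its orbit in $Y$ lies in a compact torus.

Theorem \ref{thmMain} now gives $\cN(T)\asymp T^a(\log T)^b$. On the compact torus, approximate $\Psi$ uniformly by trigonometric polynomials. A character contributes $\int_\Delta e^{i\tau\xi(\theta)}d\theta$, with $\xi$ linear. This is periodic in $\tau$ if $\xi$ is constant on $\Delta$, and tends to $0$ otherwise. So $\sigma_T(\Psi)$ is an almost periodic function of $\log T$ plus $o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coroPure}]
Suppose that all $\sigma_{j,T}$ converge. By Theorem \ref{thmMain}(1), the measures $T^{-a}(\log T)^{-b}\sum_{w\in\Gamma v}\delta_{w/T}$ converge to a Radon measure $\nu$ on $V_\R$. Replacing $T$ by $tT$ shows that $\nu(tE)=t^a\nu(E)$. So spheres are null for every norm. If some $\sigma_{j,T}$ has a non-zero limit, then $\nu\neq0$ by Theorem \ref{thmMain}(2). By homogeneity, the unit ball then has positive measure $c$.

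In case (1), the valuation $-\deg_\theta$ is Galois invariant, so the filtration of $W$ is rational. Its jumps are then non-negative by admissibility, and their sum is $0$. Hence $\lambda|_W$ is trivial. In case (2), all the blocks above are rational, so $\bZ$ is split and $\lambda|_W$ is again trivial. In both cases we may take the trivial lift of $\lambda$, and $\sigma_T$ is a fixed point mass.
\end{proof}

\subsection{Proof of Theorem \ref{thmExample}}

\begin{proof}
Let $k:=\Q(\alpha)$, and let $\alpha_1=\alpha,\alpha_2,\dots$ be the conjugates of $\alpha$. Let $D$ be a quaternion algebra over $k$ that splits at the first real place and at no other. Take
\begin{itemize}
\item $\bG:=\SL_2\times\mathrm{Res}_{k/\Q}\SL_1(D)$ and $\Gamma:=\SL_2(\Z)\times\Gamma_D$, where $\Gamma_D$ is the group of norm one units of a maximal order;
\item $V:=\Q^2\otimes_\Q D$, with $\SL_1(D)$ acting by left multiplication, and $v:=(\alpha,1)^t$.
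\end{itemize}
Put $l_i:=(\alpha_i,1)^t$. Then $(g,\gamma)v=(gl_i\otimes\gamma_i)_i$, where $\gamma_i$ is the image of $\gamma$ at the $i$-th place. The norm of this vector bounds $\norm{g}$, and then every $\norm{\gamma_i}$, also for complex points. So the orbit map is proper, the orbit is closed, and the stabilizer is finite.

At the places $i\ge2$, the element $\gamma_i$ is a unit quaternion. So for the maximum of the natural Euclidean norms,
\[
\norm{(g,\gamma)v}=\max\big(\norm{gl_1}\norm{\gamma_1},\ \norm{gl_2},\ \norm{gl_3},\dots\big).
\]
The group $\Gamma_D$ is a cocompact lattice in $\SL_2(\R)$. The number of its elements with $\norm{\gamma_1}\le R$ is $\ll R^2$, and is $\asymp R^2$ for large $R$.

Consider the set of $g\in\SL_2(\R)$ with $\norm{gl_1}\le r$ and $\norm{gl_2}\le T$. It is empty unless $rT\gg1$. It is contained in a right translate of a norm ball of radius $O(\sqrt{rT})$, so it has measure $O(rT)$. Thickening on the left, we see that it contains $O(rT)$ integral points. Sum over dyadic $r$. The pairs with $\norm{gl_1}\ge C/T$ then contribute
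\begin{equation}\label{eqTail}
\ll\sum_{r\ge C/T}rT\cdot(T/r)^2\ll T^4/C
\end{equation}
to $\cN(T)$. In particular $\cN(T)\ll T^4$.

Let $p_n/q_n$ be the convergents of $\alpha$. Let $g_n\in\SL_2(\Z)$ have rows $(q_n,-p_n)$ and $\pm(q_{n-1},-p_{n-1})$. Then $\norm{g_nl_1}\ll1/q_n$ and $T_n:=\max_{i\ge2}\norm{g_nl_i}\asymp q_n$. Every $\gamma$ with $\norm{\gamma_1}\le T_n/\norm{g_nl_1}$ gives a point $(g_n,\gamma)v$ of norm exactly $T_n$. So $\cN$ jumps by $\gg T_n^4$ at $T_n$. This rules out an asymptotic $cT^a(\log T)^b$, and proves (1).

If the partial quotients are bounded, then so is $T_{n+1}/T_n$, and $\cN(T)\gg T^4$. Conversely, suppose that $\cN(T)\gg T^4$. By \eqref{eqTail} there is $C$ such that, for every large $T$, some $g\in\SL_2(\Z)$ has $\norm{g}\ll T$ and $\norm{gl_1}\le C/T$. Given integers $p$ and $q$ with $q$ large, take $T=2Cq$. Choose a row $(q',p')$ of $g$ that is not proportional to $(q,p)$. Then
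\[
1\le|q(q'\alpha+p')-q'(q\alpha+p)|\le\tfrac12+O(q\,|q\alpha+p|).
\]
So $\alpha$ is badly approximable, that is, its partial quotients are bounded.
\end{proof}

\end{document}
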